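# The Riesz liquid drop conjecture in high dimensions: a sharp threshold in the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the liquid drop energy with kernel $|x|^{-\lambda}$ in $\mathbb R^n$, it is conjectured that balls are the only minimizers up to the mass $m_*$ at which one ball ties with two, and that no minimizer exists above $m_*$. We show that in high dimensions the conjecture is true below, and false above, the exponent
$$2\log_2n+\log_2\log_2n-0.4997\ldots+o(1).$$
It fails for the Newtonian kernel in every dimension $n\ge15$, and for some exponent in every dimension $n\ge12$. We also prove nonexistence above $(1+o(1))m_*$ for all $\lambda\le n^{1/100}$. Nonexistence for large masses was previously known only for $\lambda\le2$.

## 1. Introduction

Let $n\ge2$, $0<\lambda<n$ and $\alpha=n-\lambda$. The generalized Gamow problem is to minimize
$$\mathcal E(\Omega)=P(\Omega)+D(\Omega),\qquad D(\Omega)=\frac12\iint_{\Omega\times\Omega}\frac{dx\,dy}{|x-y|^\lambda},$$
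among sets $\Omega\subset\mathbb R^n$ of volume $m$. Let $m_*$ be the volume at which one ball has the same energy as two infinitely distant balls of half the volume. Equivalently, the ball of volume $m_*$ has $D/P=t$, where
$$t=\frac{2^{1/n}-1}{1-2^{-\alpha/n}}.$$
The central conjecture is the following; see [FN] and [MPR].

**Conjecture $G(n,\lambda)$.** *For $m\le m_*$, balls are the unique minimizers. For $m>m_*$, there is no minimizer.*

### Previous results

Balls are the unique minimizers for small $m$ [KM, BC, FFMMM]. Minimizers exist for all $m\le m_*$ [FN]. The conjecture has been proved in these cases:

- $\lambda$ sufficiently small depending on $n$ (Knüpfer–Muratov [KM], Bonacini–Cristoferi [BC]; see [MZ] for an explicit planar range);
- $(n,\lambda)=(3,1)$, the physical case (Chodosh–Gianocca [CG]);
- $n=3$ and $\lambda$ near $1$ (Gao–Zhang [GZ]);
- $(n,\lambda)=(2,1)$ (Luo–Wei [LW]).

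Even nonexistence for large $m$ is known only for $\lambda\le2$ [KM, LO, FKN, FN]. The range $\lambda>2$ is stated as open in [FN], in Goldman–Merlet–Pegon [GMP], and recently in [MPR].

Rapidly decaying kernels behave differently. Large balls can be minimizers [GMP], and non-spherical minimizers occur for screened or truncated kernels [BMP]. To our knowledge, no non-spherical minimizer was known for a Riesz kernel.

### New results

Set
$$\lambda_n=2\log_2n+\log_2\log_2n+\log_2\frac{e}{8\ln^22}.$$

**Theorem A.** *For every $\varepsilon>0$ there is $n_0(\varepsilon)$ such that the following holds for $n\ge n_0(\varepsilon)$.*

*(a) If $0<\lambda\le\lambda_n-\varepsilon$, then $G(n,\lambda)$ is true.*

*(b) If $\lambda_n+\varepsilon\le\lambda<n$, then both halves of $G(n,\lambda)$ are false. A spherical shell of volume $m_*$ has less energy than the ball. For every $m$ in a neighbourhood of $m_*$, minimizers exist and none of them is a ball.*

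**Theorem B.** *The conclusion of Theorem A(b) holds for the Newtonian exponent $\lambda=n-2$ whenever $n\ge15$. It also holds for $n=12,13,14$ when $\lambda$ is close to $n$. For $\lambda=n-2$ and $n\ge16$, no ball minimizes the energy per unit volume $\mathcal E(\Omega)/|\Omega|$.*

**Theorem C.** *For every $\varepsilon>0$ there is $n_0(\varepsilon)$ such that, if $n\ge n_0(\varepsilon)$ and $0<\lambda\le n^{1/100}$, there is no minimizer of volume $m\ge(1+\varepsilon)m_*$.*

In particular, for each fixed $\lambda>0$ the full conjecture holds in all sufficiently high dimensions. We do not compute $n_0$, and we do not claim that shells are the minimizers in case (b).

### Ideas of the proof

In high dimensions, and for moderate $\lambda$, the potential of a ball is about $2^{\lambda/2}$ times larger at the centre than on the boundary. Once this factor exceeds a constant times $n\sqrt\lambda$, it pays to drill a hole. Holes have been used as competitors at large mass, for instance in [MPR]. Section 2 shows that they already win at $m_*$.

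The positive results need estimates that are uniform in both the dimension and the mass.

1. Minimality bounds the mean curvature from above (Section 3). This one-sided bound gives a logarithmic Sobolev inequality near $\Omega$ (Section 4).
2. The inequality forces almost all of $\Omega$ into one ball (Section 5). This step is in the spirit of [ELS], where near-extremizers of the Gaussian inequality are compared with mixtures of Gaussians.
3. An exact second-variation identity, which extends the argument of Barbosa and do Carmo [BdC], shows that $\Omega$ is a ball (Section 6).

### Normalization

Let $B=B_1$ be the unit ball and $\omega=|B|$. After a dilation, we take the kernel in $D$ to be $K(x)=\gamma|x|^{-\lambda}$, with $\gamma$ chosen so that $m_*=\omega$. Thus
$$P(B)=n\omega,\qquad D(B)=nt\omega .$$
We write $v_\Omega=K*\mathbf 1_\Omega$.

## 2. Hollow competitors

Let $\bar v(\rho)$ be the mean of $v_B$ over $B_\rho$. Then $\bar v(1)=2nt$. Put $q(\rho)=\bar v(\rho)/\bar v(1)$.

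**Lemma 2.1.** *The conclusion of Theorem A(b) holds if, for some $\rho\in(0,1)$,*
$$t\Big[2q(\rho)-1-\rho^\alpha-\frac{\alpha}{n(1-\rho^n)}\Big]>\frac1\rho+1-\frac1n. \tag{2.1}$$

*Proof.* Let $s=\rho^n$ and $S=B\setminus B_\rho$. Then
$$P(S)=n\omega(1+s/\rho),\qquad D(S)=nt\omega\,(1-2qs+s\rho^\alpha)\le nt\omega. \tag{2.2}$$
The dilate $S'=(1-s)^{-1/n}S$ has volume $\omega$. We have $(1-s)^{1/n}\le1-\frac sn$ and $(1-s)^{-\alpha/n}\le1+\frac{\alpha s}{n(1-s)}$. Therefore
$$\frac{(1-s)\,\mathcal E(S')}{n\omega}\le1+\frac s\rho-\frac sn+t\Big(1-2qs+s\rho^\alpha+\frac{\alpha s}{n(1-s)}\Big).$$
By (2.1), the right side is less than $(1-s)(1+t)$. So $\mathcal E(S')<\mathcal E(B)$.

By continuity, balls are not minimizers for $m$ near $m_*$. Minimizers exist for $m\le m_*$ by [FN, Theorem 1]. When the ball is not minimal at $m_*$, they also exist for all $m$ slightly above $m_*$ [FN, Step 1 of the proof of Theorem 2]. ∎

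For $x\in B$ and $u\in\mathbb S^{n-1}$, let $R(x,u)$ be the distance from $x$ to $\partial B$ in the direction $u$. Polar coordinates and the intersecting chords theorem give
$$v_B(x)=\frac{\gamma n\omega}{\alpha}\operatorname{avg}_u R(x,u)^\alpha,\qquad R(x,u)R(x,-u)=1-|x|^2. \tag{2.3}$$
Integrating along parallel chords gives $\bar v(1)=\frac{\gamma n\omega}\alpha\Phi(\alpha)$, where
$$\Phi(\alpha)=\operatorname{avg}_{x,u}R^\alpha=\frac{2^\alpha\,\Gamma(\frac{\alpha+1}2)\,\Gamma(\frac n2+1)}{\sqrt\pi\,\Gamma(\frac{n+\alpha}2+1)} .$$
The function $\Phi$ is log-convex, and $\Phi(0)=\Phi(n)=1$. Stirling's formula gives $\Phi(n-\lambda)=(1+o(1))2^{-\lambda/2}$ as $n\to\infty$, uniformly for $\lambda\le n^{1/100}$. In that range, therefore,
$$nt=2\ln2+o(1),\qquad \gamma\omega=(4\ln2+o(1))\,2^{\lambda/2}. \tag{2.4}$$
The number $\lambda_n$ is chosen so that
$$4\ln2\cdot2^{\lambda_n/2}=(1+o(1))\,n\sqrt{e\lambda_n}. \tag{2.5}$$

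### Proof of Theorem A(b)

The arithmetic–geometric mean inequality in (2.3), and Jensen's inequality applied to $|x-y|^2$, give respectively
$$\bar v(\rho)\ge\frac{\gamma n\omega}\alpha(1-\rho^2)^{\alpha/2},\qquad \bar v(\rho)\ge\gamma\omega(1+\rho^2)^{-\lambda/2}. \tag{2.6}$$

Suppose first that $\lambda_n+\varepsilon\le\lambda\le11\ln n$, and take $\rho=\lambda^{-1/2}$. The left side of (2.1) is $\bar v(\rho)/n-o(1)$. By (2.4)–(2.6), and since $2^{\lambda/2}/\sqrt\lambda$ is increasing in this range, it is at least $(2^{\varepsilon/2}-o(1))\sqrt\lambda$. The right side is $(1+o(1))\sqrt\lambda$. So (2.1) holds.

Suppose now that $\lambda\ge11\ln n$, and take $\rho=1/2$. Since $t\ge1/\alpha$, it suffices to show $q(1/2)\ge1+2\alpha$. By (2.6),
$$q(1/2)\ge\Phi(\alpha)^{-1}\max\Big\{(3/4)^{\alpha/2},\ \frac\alpha n(4/5)^{\lambda/2}\Big\}.$$
Stirling's formula gives $\Phi(n/2)^{2/n}\to4/3^{3/2}<0.78$ and $\Phi(50)\le Cn^{-25}$. By log-convexity, for large $n$,
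$$\Phi(\alpha)\le0.78^{\min(\alpha,\lambda)},\qquad\text{and}\qquad\Phi(\alpha)\le(C/\sqrt n)^\alpha\ \text{ if }\alpha\le50 .$$
For large $n$ this settles all cases:

- if $\alpha\le50$, then $q(1/2)\ge e^{2\alpha}\ge1+2\alpha$;
- if $50\le\alpha\le n/2$, then $q(1/2)\ge1.1^\alpha\ge1+2\alpha$;
- if $\alpha\ge n/2$, then $q(1/2)\ge\frac12\,1.1^\lambda\ge\frac12n^{1.04}\ge1+2\alpha$. ∎

### Proof of Theorem B

Let $\alpha=2$. In $B$, the potential $v_B$ is proportional to $n-(n-2)|x|^2$. Hence
$$q(\rho)=\tfrac14\big(n+2-(n-2)\rho^2\big),\qquad 2q-1-\rho^2=\tfrac n2(1-\rho^2).$$
Also $t=z^2/(1+z)$ with $z=2^{1/n}$. By convexity, $t\ge\frac12+\frac34(z-1)\ge\frac12+\frac{0.519}n$. For $\rho=1/2$ and $n\ge15$, the left side of (2.1) minus the right side is thus at least
$$\Big(\frac12+\frac{0.519}n\Big)\Big(\frac{3n}8-\frac{2.01}n\Big)-3+\frac1n=\frac{3n}{16}-2.805375-\frac{0.005}n-\frac{1.04319}{n^2}.$$
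This increases with $n$ and exceeds $0.002$ at $n=15$.

The ball with least energy per volume satisfies $P=2D$. If we normalize that ball to be $B$, then (2.2) holds with $\frac12$ in place of $t$. For $\rho=1/2$ and $n\ge16$,
$$\mathcal E(S)-(1-s)\mathcal E(B)=n\omega s\,(3-3n/16)\le0 .$$
Since $P(S)>2D(S)$, a slight dilation of $S$ strictly lowers its energy per volume. So no ball minimizes this ratio.

Finally, fix $n$, take $\rho=3^{-1/2}$ and let $\alpha\to0$. Then $\alpha t\to n(2^{1/n}-1)/\ln2\ge1+\frac{\ln2}{2n}$. By (2.3),
$$\frac{2(q-1)}\alpha\to\operatorname{avg}_{B_\rho}\ln(1-|x|^2)-\operatorname{avg}_{B}\ln(1-|x|^2)=\sum_{j\ge1}\frac{n(1-3^{-j})}{j(n+2j)}=:a_n .$$
The limit of the left side of (2.1) is therefore at least
$$b_n=\Big(1+\frac{\ln2}{2n}\Big)\Big(a_n+\frac{\ln3}2-\frac1{n(1-3^{-n/2})}\Big).$$
Here $a_n$ is the harmonic number $H_{n/2}$ minus a geometrically convergent series. Direct evaluation gives:

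| $n$ | $a_n>$ | $b_n>$ | $\sqrt3+1-1/n<$ |
|---|---|---|---|
| 12 | 2.111 | 2.651 | 2.649 |
| 13 | 2.18 | 2.72 | 2.66 |
| 14 | 2.24 | 2.78 | 2.67 |

So (2.1) holds for small $\alpha$ in these dimensions. ∎

## 3. First estimates on minimizers

From now on $n$ is large, $0<\lambda\le n^{1/100}$, and $\Omega$ is a minimizer of volume $V=M\omega$ with $M\ge1$. No upper bound on $M$ is assumed. The constants $C,c>0$ are absolute. The symbol $o(1)$ denotes a quantity tending to $0$ as $n\to\infty$, uniformly in $\lambda$ and $\Omega$. Put
$$L=n^{1/60},\qquad\eta=L^{-4},\qquad\mathsf m(U)=|\Omega\cap U|/\omega .$$
Thus $\sqrt n=L^{30}$ and $(1+\lambda)\ln n=o(L)$. We write $U^\delta$ for the open $\delta$-neighbourhood of $U$, and $P,D,v$ for $P(\Omega),D(\Omega),v_\Omega$.

We use the following standard facts; see [BC, Theorem 2.7 and Section 3] and [FFMMM].

*Regularity.* The set $\Omega$ is an almost-minimizer of the perimeter and can be taken open and bounded. Its boundary is the union of a $C^3$ hypersurface $\Sigma$ and a closed singular set of dimension at most $n-8$. A boundary point touched by an exterior ball lies in $\Sigma$, because a minimizing cone contained in a half-space is a half-space.

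*First variation.* Let $\sigma$ be the area measure of $\Sigma$, $\nu$ its outer normal, $A$ its second fundamental form, and $H=\operatorname{div}_\Sigma\nu$. There is a constant $\mu$ such that
$$H+v=\mu\ \text{ on }\Sigma,\qquad nV\mu=(n-1)P+(n+\alpha)D. \tag{3.1}$$

*Second variation.* Write $K[f]=\iint K(x-y)f(x)\cdot f(y)\,d\sigma\,d\sigma$. For Lipschitz $f$ with compact support in $\Sigma$ and $\int f\,d\sigma=0$,
$$Q(f):=\int_\Sigma\big(|\nabla_\Sigma f|^2-|A|^2f^2+f^2\partial_\nu v\big)\,d\sigma+K[f]\ge0. \tag{3.2}$$

We also use the cutting argument of [FKN]. Cutting $\Omega$ along a sphere and moving the two pieces apart shows that, for every $a$ and almost every $s$,
$$\int_{\Omega\cap B_s(a)}\int_{\Omega\setminus B_s(a)}K(x-y)\,dx\,dy\le2\mathcal H^{n-1}(\Omega\cap\partial B_s(a)). \tag{3.3}$$

**Lemma 3.1.** *We have $\mathcal E(\Omega)\le(n+3)V$. Moreover:*

*(i) $\int\psi\,d\sigma\le\omega\int(|\nabla\psi|+4n\psi)\,d\mathsf m$ for locally Lipschitz $\psi\ge0$. Also $\sigma(B_r(x))\le5n\omega r^{n-1}$ for $r\le1$.*

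*(ii) $\int e^{-|x-y|/n^2}d\mathsf m(y)\le e^{L-1}$ for every $x$. In particular $\mathsf m(B_{n^2}(x))\le e^L$.*

*(iii) $H\le\mu\le n+6$.*

*Proof.* Any volume $s\ge\omega/2$ can be divided among distant equal balls with volumes in $[\omega/2,\omega]$. By (2.4), their energy is less than $(n+3)s$. This gives the first claim.

We next show that
$$\mathcal E(\Omega)\le\mathcal E(\Omega')+4n|\Omega\setminus\Omega'|\qquad\text{for }\Omega'\subset\Omega. \tag{3.4}$$
Let $s=|\Omega\setminus\Omega'|$. If $s\ge\omega/2$, add distant balls to $\Omega'$. Otherwise dilate $\Omega'$ to volume $V$. With $j=V/(V-s)$, this gives $\mathcal E(\Omega)\le jP(\Omega')+j^2D(\Omega')$. Dividing by $j$ yields $\mathcal E(\Omega)-\mathcal E(\Omega')\le3s\,\mathcal E(\Omega)/V\le4ns$.

Apply (3.4) to $\Omega\setminus U$, where $U=\{\psi>s\}$. For almost every $s$,
$$\sigma(U)+D(\Omega\cap U)\le\mathcal H^{n-1}(\Omega\cap\{\psi=s\})+4n|\Omega\cap U|. \tag{3.5}$$

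(i) Integrate (3.5) in $s$ and use the coarea formula. For the second assertion, take $U$ to be a ball.

(ii) Let $y(R)=\mathsf m(B_R(x))$. Since $\gamma\omega\ge2$, (3.5) gives $y'\ge(2R)^{-\lambda}y^2-4ny$. Fix $R$ and put $b=(2R+2)^{-\lambda}$. If $y(R)\ge8n/b$, then $y'\ge by^2/2$ on $(R,R+1)$. This gives $1/y(R)\ge b/2$, a contradiction. Hence $y(R)\le8n(2R+2)^\lambda$, and the integral in (ii) equals
$$\int_0^\infty e^{-s}y(n^2s)\,ds\le n^{C(1+\lambda)}\le e^{L-1}.$$

(iii) The isoperimetric inequality gives $P/V\ge nM^{-1/n}\ge n-\ln M$. So $D/V\le3+\ln M$. Compare $\Omega$ with its dilate of volume $V-\omega$ together with a distant unit ball. With $z=1/M$,
$$P+D\le(1-z)^{1-1/n}P+(1-z)^{1+\alpha/n}D+(n+3)\omega .$$
We have $(1-z)^{1-1/n}\le1-(1-\frac1n)z$ and $(1-z)^{1+\alpha/n}\le1-(1+\frac\alpha n)z+z^2$. With (3.1), these give $\mu\le n+3+(3+\ln M)/M\le n+6$. ∎

Let $d=\operatorname{dist}(\cdot,\Omega)$. Up to a null set, $\mathbb R^n\setminus\Omega$ is parametrized injectively by $y+s\nu(y)$. Here $y\in\Sigma$, and $s=d$ runs from $0$ to the cut distance at $y$. The Jacobian is $J=\prod_i(1+s\kappa_i)$, where the $\kappa_i$ are the principal curvatures and all factors are positive. Concavity of $\kappa\mapsto\kappa/(1+s\kappa)$ and Lemma 3.1(iii) give
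$$\partial_s\ln J\le\frac{H}{1+sH/(n-1)}\le\frac{n+6}{1+s},\qquad J\le(1+s)^{n+6}. \tag{3.6}$$

**Lemma 3.2.** *For $0<\rho<1/2$,*
$$|\Omega^\rho|\ge(1-2\rho)(1+\rho e^{-L/n})^nV .$$
*Moreover $D\le2LV$ and $\mu\ge n-2L$.*

*Proof.* Tile space by cubes of side $n$, and shrink each to the concentric cube of side $n-2\rho$. For some translate of the tiling, the smaller cubes contain a fraction at least $(1-2\rho/n)^n\ge1-2\rho$ of $\Omega$. The resulting pieces of $\Omega$ have disjoint $\rho$-neighbourhoods. Each has volume at most $e^L\omega$, by Lemma 3.1(ii). The Brunn–Minkowski inequality, applied to each piece, gives the first claim.

By (3.6), $|\Omega^\rho|\le V+P\int_0^\rho(1+s)^{n+6}ds$. Letting $\rho\to0$ gives $P\ge(n-L-2)V$. The other claims follow from $\mathcal E(\Omega)\le(n+3)V$ and (3.1). ∎

## 4. A logarithmic Sobolev inequality near the minimizer

Put $r=1+d$ and
$$G=\Big(\frac n{2\pi}\Big)^{n/2}e^{-nr^2/2},\qquad k=\sqrt n\Big(r^2-1+\frac4n\Big),\qquad F=k\sqrt G .$$
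Define finite measures $\mathsf g=G\,dx$ and $\mathsf f=F^2dx$ on $\mathbb R^n$. By Stirling's formula, up to absolute constants,
$$G\asymp\omega^{-1}n^{-1/2}e^{-nd-nd^2/2}. \tag{4.1}$$
Regard $F$ as a function of $r\ge1$. Then
$$F'=-\tfrac12n^{3/2}\,r(r^2-1)\sqrt G\le0,\qquad F'(1)=0,$$
and a second differentiation gives
$$-F''-\frac{n+6}rF'=\Big(\frac{n^2}2-\frac{n^2r^2}4\Big)F+\frac{11}2n^{3/2}(r^2-1)\sqrt G\le\frac n2\Big(n-\frac{nr^2}2+11\Big)F. \tag{4.2}$$

**Lemma 4.1.** *(i) If $\psi>0$ and $\ln\psi$ is $\sqrt n$-Lipschitz, then $\int\psi\,d(\mathsf f+\mathsf g)\le C\int\psi\,d\mathsf m$.*

*(ii) If $U$ lies in a ball of radius $n^2$ and $\delta>0$, then $(\mathsf f+\mathsf g)(U)\le C\,\mathsf m(U^\delta)+Ce^{L-\delta\sqrt n/2}$.*

*(iii) $\mathsf m\le Cn^{3/2}\,\mathsf f$ and $\mathsf f(\mathbb R^n)\ge cM$.*

*Proof.* (i) The integral over $\Omega$ is controlled by (4.1). Outside $\Omega$, use normal coordinates, (3.6), and $\psi(y+s\nu)\le e^{\sqrt ns}\psi(y)$. With $u=\sqrt n\,s$, this part is at most
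$$\frac C{n\omega}\int\psi\,d\sigma\int_0^\infty(1+u)^4e^{2u-u^2/2}\,du .$$
Now apply Lemma 3.1(i).

(ii) Take $\psi=e^{-\sqrt n\operatorname{dist}(\cdot,U)}$ in (i). Outside $U^\delta$ we have $\psi(y)\le e^{-\delta\sqrt n/2}e^{1-|y-a|/n^2}$, where $a$ is the centre of the ball. Apply Lemma 3.1(ii).

(iii) The first claim follows from (4.1). For $n^{-1/2}\le\rho\le2n^{-1/2}$, Lemma 3.2 gives $|\Omega^\rho|\ge cVe^{n\rho}$. In the same range, $-(F^2)'(1+\rho)\ge c\,\omega^{-1}\sqrt n\,e^{-n\rho}$. Hence
$$\mathsf f(\mathbb R^n)=-\int_0^\infty|\Omega^\rho|\,(F^2)'(1+\rho)\,d\rho\ge cM .\qquad∎$$

**Lemma 4.2.** *If $g$ is bounded and Lipschitz with $\int g^2d\mathsf f=1$, then*
$$\int g^2\ln(g^2k^2)\,d\mathsf f\le\frac2n\int|\nabla g|^2d\mathsf f+11 .$$

*Proof.* Let $u=gF$. The Euclidean form of Gross's inequality [LL, Theorem 8.14] states
$$\int u^2\ln u^2\,dx+n+\frac n2\ln\frac{2\pi}n\le\frac2n\int|\nabla u|^2dx .$$
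Its left side equals $\int g^2\ln(g^2k^2)\,d\mathsf f+\int(n-nr^2/2)u^2dx$. On the right,
$$\int|\nabla u|^2dx=\int|\nabla g|^2d\mathsf f+\int\nabla F\cdot\nabla(g^2F)\,dx .$$
Integrate the last term by parts along each normal ray. The boundary term vanishes on $\Sigma$, because $F'(1)=0$. It is nonpositive at the far end, because $F'\le0$. By (3.6) and (4.2),
$$\frac2n\int\nabla F\cdot\nabla(g^2F)\,dx\le\int\Big(n-\frac{nr^2}2+11\Big)u^2dx .$$
Combining these relations proves the lemma. ∎

The next lemma is an Agmon-type estimate. It says that if an annulus carries little mass, then its middle carries almost none.

**Lemma 4.3.** *There is an absolute $c_0>0$ with the following property. Let $\mathcal A_\ell=\{x:\,\big||x|-s\big|<\ell\}$, where $s+4\ell\le n^2$ and $\ell\sqrt n\ge L^2$. If $\mathsf m(\mathcal A_{4\ell})\le c_0$, then $\mathsf f(\mathcal A_\ell)\le e^{-\ell\sqrt n}$.*

*Proof.* Let $U=\mathcal A_{3\ell}$. For small $c_0$, Lemma 4.1(ii) gives $(\mathsf f+\mathsf g)(U)\le e^{-13}$. If $g$ vanishes outside $U$, Jensen's inequality bounds the left side in Lemma 4.2 from below by $-\ln\mathsf g(U)\ge13$. Thus every such $g$ satisfies
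$$\sqrt n\,\|g\|_{L^2(\mathsf f)}\le\|\nabla g\|_{L^2(\mathsf f)} .$$
Take $g=\exp\big(\frac{\sqrt n}2(3\ell-||x|-s|)_+\big)-1$. Since $|\nabla g|\le\frac{\sqrt n}2(g+\mathbf 1_U)$, we get $\int g^2d\mathsf f\le\mathsf f(U)\le1$. On $\mathcal A_\ell$ we have $g\ge e^{\ell\sqrt n}-1$, and the claim follows. ∎

## 5. Concentration and the proof of Theorem C

For a unit vector $\theta$, consider the equatorial belt
$$T_\theta=\{y:\ 1-\eta\le|y|\le1+4\eta,\ |y\cdot\theta|\le4\sqrt\eta\}.$$
The set $B_{1+4\eta}\setminus T_\theta$ is covered by $B_{1-\eta}$ and two balls of squared radius $(1+4\eta)^2-16\eta\le1-2\eta$. Therefore
$$|B_{1+4\eta}\setminus T_\theta|\le3e^{-\eta n}\omega=3e^{-L^{56}}\omega. \tag{5.1}$$
If $x\in\mathbb R\theta$ and $y\in T_\theta^\eta$, then $|x-y|^2=(1+|x|^2)(1+O(\sqrt\eta))$. Since $(\lambda+1)\sqrt\eta=o(1)$, for such $x$ and $y$ we have
$$|x-y|^{-p}=(1+o(1))(1+|x|^2)^{-p/2},\qquad p\in\{\lambda,\lambda+1\}. \tag{5.2}$$

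**Proposition 5.1.** *We have $M\le3L^6$. After a translation, $\mathsf m(\mathbb R^n\setminus B_{1+4\eta})\le e^{-L^{18}}$.*

*Proof.* **Step 1: finding a centre.** Let $X$ have law $\mathsf f/\mathsf f(\mathbb R^n)$, and let $\xi$ be an independent standard Gaussian vector. For $\tau\ge1$ put $Z=X+\tau^{-1/2}\xi$. Given $Z=z$, the density of $X$ with respect to $\mathsf f$ is
$$p_z(x)=e^{-\tau|x-z|^2/2}\Big/\int e^{-\tau|y-z|^2/2}\,d\mathsf f(y).$$
Set $a(Z)=\mathbb E[X\mid Z]$ and $h(\tau)=\mathbb E\ln p_Z(X)$. The function $h$ differs from the mutual information of $X$ and $Z$ by the constant $\ln\mathsf f(\mathbb R^n)$. The Guo–Shamai–Verdú identity [GSV], valid whenever $X$ has finite second moment, states that
$$h'(\tau)=\tfrac12\,\mathbb E|X-a(Z)|^2 .$$
The right side is nonincreasing in $\tau$, since adding independent noise cannot reduce the least mean square error.

Apply Lemma 4.2 to $g=\sqrt{p_z}$, use $k^2\ge1/n$, and average over $z$. This gives
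$$h(\tau)\le\frac2n\cdot\frac{\tau^2}4\,\mathbb E|X-Z|^2+11+\ln n\le\frac\tau2+L. \tag{5.3}$$
For a lower bound, let $Y=e^{-|X-Z|/n^2}/p_Z(X)$. Lemmas 4.1(i) and 3.1(ii) give $\mathbb E[Y\mid Z]\le Ce^L$. Hence the negative part of $\ln p_Z(X)$ satisfies
$$\mathbb E(\ln p_Z(X))_-\le\mathbb E\ln(1+Y)+n^{-2}\,\mathbb E|X-Z|\le2L. \tag{5.4}$$
In particular $h(1)\ge-2L$. Now fix $\tau=L^6$. By concavity of $h$,
$$\mathbb E|X-a(Z)|^2\le\frac{2(h(\tau)-h(1))}{\tau-1}\le\frac{\tau+6L}{\tau-1}\le1+\eta .$$
Also $\mathbb E(\ln p_Z(X))_+\le L^6$, by (5.3) and (5.4). Markov's inequality gives
$$\mathbb P\big(|X-a(Z)|<1+\eta\big)\ge\eta/2,\qquad\mathbb P\big(\ln p_Z(X)>L^{11}\big)\le L^{-5}.$$

Let $\tilde v(x)=\gamma\int_\Omega\max(1,|x-y|)^{-\lambda}dy$. Then $\tilde v\le v$, and $\ln\tilde v$ is $\lambda$-Lipschitz. Lemmas 4.1 and 3.2 give $\mathbb E\tilde v(X)\le CD/V\le CL$. So $\mathbb P(\tilde v(X)>L^6)\le CL^{-5}$.

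With probability at least $\eta/4$, therefore, all three conditions
$$|X-a(Z)|<1+\eta,\qquad p_Z(X)\le e^{L^{11}},\qquad\tilde v(X)\le L^6$$
hold. Choose $z$ for which their conditional probability is at least $\eta/4$, and translate so that $a(z)=0$. Then $U=B_{1+\eta}\cap\{\tilde v\le L^6\}$ satisfies $\mathsf f(U)\ge\frac\eta4e^{-L^{11}}$. Put $\Omega_0=\Omega\cap U^\eta$. By Lemma 4.1(ii),
$$\mathsf m(\Omega_0)\ge e^{-2L^{11}},\qquad\Omega_0\subset B_{1+2\eta},\qquad\tilde v\le2L^6\text{ on }\Omega_0. \tag{5.5}$$

**Step 2: the mass near the centre.** By (5.1) and (5.5), every belt $T_\theta$ contains all but a fraction $o(1)$ of $\Omega_0$. So for each $x\in B_{1+4\eta}$, using (2.4),
$$\gamma\int_{\Omega_0}\max(1,|x-y|)^{-\lambda}dy\ge(1-o(1))\gamma2^{-\lambda/2}|\Omega_0|\ge|\Omega_0|/\omega .$$
Integrate over $x\in\Omega\cap B_{1+4\eta}$. The left side becomes at most $\int_{\Omega_0}\tilde v$. Thus
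$$\mathsf m(B_{1+4\eta})\le2L^6. \tag{5.6}$$

**Step 3: a cheap cut.** Let $\ell=L^{-11}$. The region $1+2\eta<|x|<1+4\eta$ contains $\lfloor L^7/4\rfloor$ disjoint annuli of the form $\mathcal A_{4\ell}$. By (5.6), one of them has $\mathsf m$-measure at most $c_0$. For that annulus, Lemmas 4.3 and 4.1(iii) give $\mathsf m(\mathcal A_\ell)\le Cn^{3/2}e^{-L^{19}}$.

Average (3.3) over the spheres in $\mathcal A_\ell$, and use (5.5). We obtain
$$\gamma\omega\,(2n^2)^{-\lambda}e^{-2L^{11}}\,\mathsf m(B_{n^2}\setminus B_{1+4\eta})\le C\ell^{-1}n^{3/2}e^{-L^{19}} .$$
Hence $\mathsf m(B_{n^2}\setminus B_{1+4\eta})\le e^{-L^{18}}$.

**Step 4: nothing lies farther out.** Apply Lemma 4.3 with $s=5n$ and $\ell=n$. It gives $\mathsf f(\{4n<|x|<6n\})\le e^{-n^{3/2}}$. On the other hand, (4.1) gives $\mathsf f(B_1(x))\ge e^{-2n}$ for every $x\in\overline\Omega$. So $\overline\Omega$ misses a neighbourhood of $\partial B_{5n}$, and (3.3) forces $\Omega\subset B_{5n}$. Together with Steps 2 and 3, this proves the proposition. ∎

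By Proposition 5.1 and (5.1),
$$\mathsf m(\mathbb R^n\setminus T_\theta)\le2e^{-L^{18}}\quad\text{for every }\theta. \tag{5.7}$$
By rearrangement, a set of volume $\delta\omega$ contributes at most $\frac n{n-p}\,\omega\,\delta^{1-p/n}$ to $\int|x-y|^{-p}dy$. So (5.2), (5.7) and (2.4) give, uniformly in $x\in\mathbb R^n$,
$$v(x)=(4\ln2+o(1))\,M\Big(\frac2{1+|x|^2}\Big)^{\lambda/2}+o(1), \tag{5.8}$$
$$|\nabla v(x)|\le C\lambda M\Big(\frac2{1+|x|^2}\Big)^{\lambda/2}+o(1). \tag{5.9}$$

**Proof of Theorem C.** By the isoperimetric inequality, (5.7) and (5.8),
$$\mathcal E(\Omega)/V\ge n-\ln M+(2\ln2-o(1))M .$$
Compare $\Omega$ with two distant balls of volume $V/2$. Since $M\le3L^6$,
$$\mathcal E(\Omega)/V\le n(M/2)^{-1/n}+nt(M/2)^{\alpha/n}=n-\ln M+\ln2+(\ln2+o(1))M .$$
Therefore
$$M=1+o(1). \tag{5.10}$$
This is Theorem C. ∎

## 6. Rigidity

**Lemma 6.1.** *If $f\in L^2(\sigma)$ has mean zero, then $K[f]\le o(n)\int|f|^2d\sigma$.*

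*Proof.* Let $K_0=\gamma2^{-\lambda/2}\le3/\omega$. Subtracting this constant from the kernel does not change $K[f]$. By Cauchy–Schwarz, it suffices to show
$$\iint(K(x-y)-K_0)^2\,d\sigma\,d\sigma=o(n^2).$$
By (5.10), $P\le2n\omega$. Apply Lemma 3.1(i) to $\psi=\min(1,\operatorname{dist}(\cdot,T_\theta)/\eta)$ and use (5.7). This gives $\sigma(\mathbb R^n\setminus T_\theta^\eta)\le10n\omega e^{-L^{18}}$ for every $\theta$.

Call $(x,y)$ *typical* if $\big||x|-1\big|\le5\eta$ and $y\in T^\eta_{x/|x|}$. There are three contributions.

- On typical pairs, $K=(1+o(1))K_0$ by (5.2). They contribute $o(n^2)$.
- The other pairs have measure at most $C(n\omega)^2e^{-L^{18}}$. Where $|x-y|\ge1/2$ we have $K\le e^L/\omega$, so those pairs contribute $o(1)$.
- By the area bound in Lemma 3.1(i), pairs with $|x-y|<1/2$ contribute at most
$$5n\omega P\gamma^2\sum_{j\ge1}2^{2\lambda(j+1)-j(n-1)}=o(1).\qquad∎$$

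Let $b$ be the barycentre of $\sigma$ and let $\beta=P/(nV)$. On $\Sigma$ define
$$w=\nu-\beta(x-b),\qquad\varphi=w\cdot\nu=1-\beta(x-b)\cdot\nu .$$
Both have mean zero, by the divergence theorem. The function $\varphi$ is the test function of [BdC]; we use it together with the components of $w$. If $w=0$, then $\Sigma$ lies in a sphere and $\Omega$ is a ball. Integrals below are taken with respect to $\sigma$.

**Lemma 6.2.** *We have $\int|A|^2<\infty$, and*
$$\int|\nabla_\Sigma w|^2\le3\int|\nabla v||w|^2+K[\varphi], \tag{6.1}$$
$$\int|A|^2|w|^2\le2\int|\nabla v||w|^2+K[\varphi]+K[w]. \tag{6.2}$$

*Proof.* **The singular set.** The singular set is compact and $\mathcal H^{n-3}$-null, and $\sigma$ satisfies the area bound of Lemma 3.1(i). The usual covering argument gives Lipschitz cutoffs $0\le\zeta_j\le1$, compactly supported in $\Sigma$, with $\zeta_j\to1$ pointwise and $\int|\nabla_\Sigma\zeta_j|^2\to0$. The area bound also shows that the form $K[\cdot]$ is bounded on $L^2(\sigma)$.

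Fix $f_0\in C^1_c(\Sigma)$ with $\int f_0=1$. Testing (3.2) with $\zeta_j-(\int\zeta_j)f_0$ and using Fatou's lemma gives $\int|A|^2<\infty$. Testing with $\zeta_jf-(\int\zeta_jf)f_0$ then extends (3.2) to all bounded mean-zero $f\in C^1(\Sigma)$ with $\nabla_\Sigma f\in L^2$. This class contains $\varphi$ and the components $w_i$. The same cutoffs justify the divergence theorem for tangential $C^1$ fields in $L^2$ with integrable divergence.

**A local identity.** From $\Delta_\Sigma x=-H\nu$ and $\Delta_\Sigma\nu=\nabla_\Sigma H-|A|^2\nu$ we get
$$\Delta_\Sigma w=\nabla_\Sigma H-(|A|^2-\beta H)\nu,$$
$$\Delta_\Sigma\varphi=w\cdot\nabla_\Sigma H+(|A|^2-\beta H)-|A|^2\varphi .$$
Multiply these by $w$ and $\varphi$ respectively, add, and integrate. The terms containing $|A|^2-\beta H$ cancel. Since $\nabla_\Sigma H=-\nabla_\Sigma v$,
$$\int\big(|\nabla_\Sigma w|^2+|\nabla_\Sigma\varphi|^2-|A|^2\varphi^2\big)=\int(1+\varphi)\,w\cdot\nabla_\Sigma v .$$
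Because $w\cdot\nabla v=w\cdot\nabla_\Sigma v+\varphi\,\partial_\nu v$, this reads
$$Q(\varphi)+\int|\nabla_\Sigma w|^2=\int w\cdot\nabla_\Sigma v+\int\varphi\,w\cdot\nabla v+K[\varphi]. \tag{6.3}$$

**Removing the linear term.** Consider the bivector $\Theta=\nu\wedge w=-\beta\,\nu\wedge(x-b)$. The divergence theorem and the radial symmetry of $K$ give
$$\int K(x-y)\nu(y)\,d\sigma(y)=-\nabla v(x),\qquad\int K(x-y)\,\nu(y)\wedge(y-x)\,d\sigma(y)=0 .$$
Hence
$$\int K(x-y)\Theta(y)\,d\sigma(y)=\beta\,\nabla v\wedge(x-b)=\nabla v\wedge(\nu-w).$$
Taking the inner product with $\nu\wedge w$ and integrating,
$$\begin{aligned}K[\Theta]&=\int\Big((\varphi-|w|^2)\,\partial_\nu v-(1-\varphi)\,w\cdot\nabla v\Big)\\&=\int\Big(-w\cdot\nabla_\Sigma v+\varphi\,w\cdot\nabla v-|w|^2\partial_\nu v\Big).\end{aligned}$$
Adding this to (6.3) yields the identity
$$Q(\varphi)+K[\Theta]+\int|\nabla_\Sigma w|^2=\int\big(2\varphi\,w\cdot\nabla v-|w|^2\partial_\nu v\big)+K[\varphi]. \tag{6.4}$$

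We have $Q(\varphi)\ge0$. Also $K[\Theta]\ge0$, because the Riesz kernel is positive definite. Since $|\varphi|\le|w|$, (6.1) follows. Finally, $\sum_iQ(w_i)\ge0$ means
$$\int|A|^2|w|^2\le\int|\nabla_\Sigma w|^2+\int|w|^2\partial_\nu v+K[w].$$
Together with (6.4), this gives (6.2). ∎

### Proof of Theorem A(a)

Let $\lambda\le\Lambda:=\lambda_n-\varepsilon$. We first show that every minimizer with $M\ge1$ is a ball. Put $N=\int|w|^2$.

By (5.8)–(5.10) and (2.5),
$$|\nabla v|\le n\ln^2n\quad\text{on }\mathbb R^n,$$
$$v+|\nabla v|\le C\lambda_n(32/17)^{\lambda_n/2}=o(n)\quad\text{outside }B_{1/4}. \tag{6.5}$$
The first bound, (6.1) and Lemma 6.1 give
$$\int|\nabla_\Sigma w|^2\le4n(\ln^2n)\,N. \tag{6.6}$$

It remains to control the part of $\Sigma$ near the origin, where a hole could lie. This is where the exact threshold enters. For $|x|\le1/2$, (5.8), (5.10) and (2.5) give
$$|x|\,v(x)\le(4\ln2+o(1))\,2^{\Lambda/2}\sup_{\rho>0}\frac\rho{(1+\rho^2)^{\Lambda/2}}+o(1)=(2^{-\varepsilon/2}+o(1))\,n,$$
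since the supremum is $(1+o(1))(e\Lambda)^{-1/2}$. Also $|H|\le\max(\mu,v)$ and $\mu\le n+6$. So there is $\delta=\delta(\varepsilon)>0$ such that, for large $n$,
$$n-1-H\,x\cdot\nu\ge\delta n\quad\text{on }\Sigma\cap B_{1/2}.$$
The left side is the tangential divergence of $x^{\top}=x-(x\cdot\nu)\nu$.

Let $\zeta$ be a smooth cutoff supported in $B_{1/2}$, equal to $1$ on $B_{1/4}$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C$. Put $f=\zeta w$. Integrating $\operatorname{div}_\Sigma(|f|^2x^\top)$ gives $\delta n\int|f|^2\le\int|f||\nabla_\Sigma f|$. By Cauchy–Schwarz and (6.6),
$$\int_{B_{1/4}}|w|^2\le\frac1{\delta^2n^2}\int|\nabla_\Sigma f|^2\le\frac{C\ln^2n}{\delta^2n}\,N. \tag{6.7}$$

By (6.5) and (6.7),
$$\int|\nabla v||w|^2\le\big(o(n)+C\delta^{-2}\ln^4n\big)N=o(n)\,N .$$
So (6.2) and Lemma 6.1 give $\int|A|^2|w|^2\le o(n)\,N$.

On the other hand, outside $B_{1/4}$ we have $H=\mu-v\ge(1-o(1))n$, by Lemma 3.2 and (6.5). There, $|A|^2\ge H^2/(n-1)\ge(1-o(1))n$. With (6.7), this gives
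$$\int|A|^2|w|^2\ge(1-o(1))\,nN .$$
For $n\ge n_0(\varepsilon)$ the two bounds force $N=0$. Hence $\Omega$ is a ball.

For $m>m_*$, two distant balls have less energy than one. So no minimizer exists.

At $m=m_*$, a minimizer exists by [FN, Theorem 1]. So balls are the unique minimizers there.

For $m<m_*$, scaling reduces the problem to minimizing
$$P+sD=s(P+D)+(1-s)P$$
at volume $\omega$, for some $s\in(0,1)$. The ball minimizes both terms. It is the unique minimizer of the second, by the isoperimetric inequality. ∎
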